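# Maximal hyperplane sections of $\ell_p^n$ balls for all $p>2$ and $n\ge 6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $2<p<\infty$ and every $n\ge6$, we prove that each central hyperplane section of $B_p^n$ of maximal volume is, up to symmetry, orthogonal to $(1,1,0,\dots,0)$ or to $(1,\dots,1)$. For $2<p<26.265\ldots$, the maximum was previously known only in the limit $n\to\infty$. In dimensions $3,4,5$ we reduce the problem to a one-parameter family.

## 1. Introduction

Fix $2<p<\infty$. For a unit vector $a\in\mathbb R^n$ put
$$A(a)=\frac{\operatorname{vol}_{n-1}(B_p^n\cap a^\perp)}{\operatorname{vol}_{n-1}(B_p^{n-1})},\qquad a^{(k)}=\frac{e_1+\dots+e_k}{\sqrt k}.$$
Appending zero coordinates does not change $A$. We identify vectors that differ by signs and permutations of coordinates. Write
$$T_p=A(a^{(2)})=2^{1/2-1/p},\qquad D_n=A(a^{(n)}),\qquad G_p=\Big(\frac{6\,\Gamma(1+1/p)^3}{\pi\,\Gamma(1+3/p)}\Big)^{1/2}.$$

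**Previous results.** Ball [B] proved that $a^{(2)}$ gives the maximal section of the cube. Oleszkiewicz [O] showed that $D_n\to G_p$, and that $G_p>T_p$ exactly when $p<p_0\approx26.265$. König [K, Theorem 1.1] showed that $D_n>T_p$ if $5\le p<p_0$ and $n\ge650/(p_0-p)$, or if $2<p<5$ and $n>65/(p-2)$. Eskenazis, Nayar and Tkocz [ENT] proved that $a^{(2)}$ is a maximizer for $p\ge10^{15}$.

The best previous result is due to Brazitikos and Eskenazis [BE]:
$$A(a)\le\max\{T_p,G_p\}.$$
It settles the problem for $p\ge p_0$. For $p<p_0$ it is sharp only as $n\to\infty$, and it leaves open the maximizer in a given dimension.

**New results.**

**Theorem 1.** Let $2<p<\infty$ and $n\ge6$. Then every maximizer of $A$ on $S^{n-1}$ is $a^{(2)}$ or $a^{(n)}$. In particular,
$$\max_{S^{n-1}}A=\max\{T_p,D_n\}.$$

**Theorem 2.** Let $2<p<\infty$ and $n\ge3$. Every local maximizer of $A$ on $S^{n-1}$ is proportional to $(1,1,\tau,\dots,\tau)$ for some $\tau\in[0,1]$.

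**Corollary 3.**

- (a) If $2<p\le4$, then $a^{(n)}$ is the only maximizer for every $n\ge6$.
- (b) If $2<p<p_0$, let $n_0$ be the least $n\ge6$ with $D_n\ge T_p$. The only maximizer is $a^{(2)}$ for $6\le n<n_0$, and $a^{(n)}$ for $n>n_0$.
- (c) If $p\ge p_0$, then $a^{(2)}$ is the only maximizer for every $n\ge2$.
- (d) If $p\ge13$, then $a^{(2)}$ is the only maximizer for $2\le n\le6$.

The proofs do not use the main theorem of [BE], and they give a new proof of it. For $n\in\{3,4,5\}$ and $p<13$ we do not determine $\tau$ in general.

**Method.** Theorem 2 is proved by bringing two squared coordinates closer together. This idea is standard for spherical sums (see [BC], [TT]). Here $A$ is not Schur monotone in general, and Sections 3 and 4 identify pairs for which the move increases $A$. Sections 5 and 6 treat the remaining family by cutting the Fourier integral at the first zero of the Fourier transform of $e^{-|s|^p}$.

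## 2. Preliminaries

Let
$$\varphi(t)=\frac1{\Gamma(1+1/p)}\int_0^\infty\cos(ts)e^{-s^p}ds,\qquad c_p=\frac{\Gamma(1+3/p)}{6\,\Gamma(1+1/p)}.$$
We use the classical formula (see [K, Proposition 2.2])
$$A(a)=\frac2\pi\Gamma(1+1/p)\,F(a),\qquad F(a)=\int_0^\infty\prod_i\varphi(a_it)\,dt\qquad(|a|=1).\tag{1}$$
Integration by parts gives $|\varphi(t)|\le1/(t\,\Gamma(1+1/p))$, $\varphi(t)=O(t^{-2})$ and $t\varphi'(t)=O(1)$.

As in [ENT], let $Y=R\xi$, where $\xi$ is uniform on $S^2$ and $R$ is independent with density proportional to $r^pe^{-r^p}$. With $\operatorname{sinc}t=\sin t/t$ we have $\varphi(t)=\mathbb E\operatorname{sinc}(tR)$, so $\varphi(|\cdot|)$ is the characteristic function of $Y$. The density of $Y$ is proportional to $|y|^{p-2}e^{-|y|^p}$. For $a>0$, the density of $aR$ is proportional to $r\,u_a(r)$, where
$$u_a(r)=r^{p-1}e^{-(r/a)^p}.$$
Each $u_a$ is log-concave, and $u_a/u_b$ is nonincreasing when $a\le b$. All random summands below are independent.

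Let $V\in(0,1)$ be independent, with density proportional to $v^2(1-v^p)^{-2/p}$. Then $V^p$ is $\mathrm{Beta}(3/p,1-2/p)$ and $R^p$ is $\mathrm{Gamma}(1+1/p)$. So $(VR)^p$ is $\mathrm{Gamma}(3/p)$, that is, $VR$ has density proportional to $s^2e^{-s^p}$. Differentiating the definition of $\varphi$ therefore gives
$$\varphi'(t)=-2c_p\,t\;\mathbb E\varphi(Vt).\tag{2}$$
This is the functional form of a beta integral for the Taylor coefficients of $\varphi$ used in [BE, Section 3].

## 3. Two inequalities for sums in $\mathbb R^3$

We write the density of a rotation invariant vector $Z$ as $\rho_Z(|\cdot|)$. Fix a unit vector $\mathbf e$ and put $\mathcal M_b\rho(d)=\mathbb E\rho(|d\mathbf e+b\xi|)$. Then $\rho_{Z+b\xi}=\mathcal M_b\rho_Z$. Since $\langle\xi,\mathbf e\rangle$ is uniform on $[-1,1]$,
$$\mathcal M_b\rho(d)=\frac1{2bd}\int_{|b-d|}^{b+d}t\rho(t)\,dt\qquad(b,d>0).\tag{3}$$

Let $\mathcal C_c$ be the class of bounded Borel functions $\rho\ge0$ on $[0,\infty)$ such that
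$$\rho(d)\ge\rho(d')\quad\text{whenever } d\le d' \text{ and } d+d'\ge2c.$$
This is the radial form of the monotonicity used in the method of moving planes. The classes increase with $c$, and they contain all bounded nonincreasing $\rho\ge0$.

**Lemma 4.** If $\rho\in\mathcal C_c$ and $0<b\le c$, then $\mathcal M_b\rho\in\mathcal C_c$.

*Proof.* Fix $d<d'$ with $d+d'\ge2c$. Increasing $c$, assume $d+d'=2c$. Put $X=|d\mathbf e+b\xi|$ and $X'=|d'\mathbf e+b\xi|$. It suffices to show $\mathbb P(X\in E)\ge\mathbb P(X'\in E)$ for each nonempty superlevel set $E$ of $\rho$. Let $s=\sup E$.

Suppose $s\le\max(c,d+b)$. If $d+b\le c$, then $X'\ge d'-b\ge c\ge s$, so $\mathbb P(X'\in E)=0$. Otherwise $d>0$. Since $d'-b\ge|d-b|$, formula (3) shows that on $[0,d+b]$ the density of $X$ is at least that of $X'$.

Suppose $s>\max(c,d+b)$. Then $E\supset(2c-s,s)\cap[0,\infty)$ and $X<s$. With $\xi_1=\langle\xi,\mathbf e\rangle$,
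$$\mathbb P(X\notin E)\le\mathbb P(d+b\xi_1\le2c-s)=\mathbb P(d'+b\xi_1\ge s)\le\mathbb P(X'\notin E).\qquad\square$$

Let $W=\sum a_iY_i$, where $a_i>0$ and the $Y_i=R_i\xi_i$ are copies of $Y$. Call $r_i=a_iR_i$ the radii. The function $\rho_W$ is bounded and uniformly continuous.

The next two propositions are stable under uniform limits of $\rho_W$. In their proofs we therefore add to $W$ a small multiple of a standard Gaussian vector. Lemma 4 then gives the following fact.

**(∗)** If $Z$ is this Gaussian vector plus terms $r_i\xi_i$ with fixed $r_i\le c$, then $\rho_Z$ and the functions $d\mapsto\mathbb P(|d\mathbf e+Z|\le t)$ belong to $\mathcal C_c$.

**Proposition 5.** The function $\rho_W$ is nonincreasing in each of the following cases:

- (a) $a_1=a_2\ge a_i$ for all $i$;
- (b) the coefficients are $(1,\tau,\dots,\tau)$, with $\tau$ occurring at least twice and $\tau^2\ge1/2$.

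*Proof.* We may assume there are at least three summands, since the case of two follows by a limit. Fix all the radii and select three, say $r_1,r_2,r_3$. Put $L=r_1+r_2+r_3$ and $d_i=L-2r_i$, so that $\sum d_i=L$. A trigonometric identity gives
$$4r_1r_2r_3\,z^2\prod_{i=1}^3\operatorname{sinc}(r_iz)=\sum_{i=1}^3d_i\big(\operatorname{sinc}(d_iz)-\operatorname{sinc}(Lz)\big).$$
Let $\rho$ be the conditional density of the whole sum, and let $Z$ be the sum of the unselected terms. By Fourier inversion, the identity is a formula for $-\Delta\rho$. Integrating it over the ball of radius $t$ gives
$$-16\pi r_1r_2r_3\,t^2\rho'(t)=\sum_{i=1}^3d_iH(d_i),\qquad H(d)=\mathbb P(|d\mathbf e+Z|\le t)-\mathbb P(|L\mathbf e+Z|\le t).$$
The function $H$ is even. If the unselected radii are at most $L/2$, then $H\ge0$ on $[-L,L]$ by (∗). We show that $\sum d_iH(d_i)$ has nonnegative integral when each selected radius is given the weight $u_{a_i}$.

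(a) Partition the probability space according to the index $i$ of the largest radius. Let $j$ be the first element of $\{1,2\}\setminus\{i\}$. Fix $\sigma=r_i+r_j$ and all other radii, and let $c$ be the largest of those others. Select $r_i,r_j,c$. Then $L=\sigma+c\ge2c$.

The variable $r=r_i$ ranges over $(r_*,\sigma)$, where $r_*=\max(c,\sigma/2)$. Its weight $u_{a_i}(r)u_{a_j}(\sigma-r)$ is nonincreasing there, because $a_i\le a_j$. So it suffices to integrate with constant weight over intervals $(r_*,r^*)$ with $r^*\le\sigma$.

The three numbers $d$ are $L-2r$, $2r+c-\sigma\ge0$ and $\sigma-c\ge0$. The function $\mathcal H(d)=\frac12\int_0^dsH(s)\,ds$ is even and nondecreasing on $[0,L]$.

- If $r_*=c$, the first number contributes $\mathcal H(\sigma-c)-\mathcal H(L-2r^*)\ge0$.
- If $r_*=\sigma/2$, the first two together contribute $\mathcal H(c+y)-\mathcal H(c-y)\ge0$, where $y=2r^*-\sigma$.

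The remaining contributions are nonnegative.

(b) Select $r_1$ and the two largest other radii, labelled $r_2,r_3$ in the order of their indices. Fix the remaining radii and let $c$ be their maximum ($c=0$ if there are none). Again $L\ge2c$. The selected radii have the product weight with factors $q_1=u_1$ and $q_2=q_3=u_\tau\mathbf 1_{(c,\infty)}$.

Let $Q_i$ be the convolution of the two factors other than $q_i$. Given $L$, the weight of $d_i=d$ is proportional to $q_i(\frac{L-d}2)Q_i(\frac{L+d}2)$. If $Q_i/q_i$ is nondecreasing, this weight is at least as large at $d>0$ as at $-d$, which suffices.

For $i=2,3$ we have $Q_i=u_1*q_i$. Both $Q_i$ and $q_i$ vanish on $[0,c]$, and the monotonicity follows from log-concavity of $q_i$.

For $i=1$, put $h(w)=(1+w)^p+(1-w)^p-2$. Substituting $r_2=\frac z2(1+yz^{-p})$ shows that $Q_1(z)/u_1(z)$ is a constant multiple of
$$e^{z^p(1-2(2\tau)^{-p})}\int_0^{z^p(1-2c/z)_+}(1-y^2z^{-2p})^{p-1}\exp\!\big(-(2\tau)^{-p}z^ph(yz^{-p})\big)\,dy .$$
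Every factor and the upper limit are nondecreasing in $z$, since $(2\tau)^p\ge2$ and $h$ is convex with $h(0)=0$. $\square$

Define
$$J(\alpha,\beta)=(\alpha^2-\beta^2)\big[\rho_W(|\alpha-\beta|)-\rho_W(\alpha+\beta)\big].$$
If $\rho_W$ is nonincreasing, then $J\ge0$ for $\alpha>\beta$. In general we have the following substitute.

**Proposition 6.** Suppose $a_i\le\lambda$ for all $i$. If $\beta>0$ and $\omega:[\beta,\infty)\to[0,1]$ is nondecreasing, then
$$\int_\beta^\infty J(\alpha,\beta)\,u_\lambda(\alpha)\,\omega(\alpha)\,d\alpha\ge0 .$$

*Proof.* Partition according to the index $i$ of the largest radius $r=r_i$. Fix the other radii, let $c$ be their maximum ($0$ if there are none), and let $Z$ be the sum of the other terms. Also fix $\sigma=\alpha+r$.

Put $v(t)=t\rho_Z(|t|)$, an odd function. By (3), we must integrate
$$j(\alpha)=2r(\alpha^2-\beta^2)\big[\mathcal M_r\rho_Z(\alpha-\beta)-\mathcal M_r\rho_Z(\alpha+\beta)\big]=(\alpha+\beta)\int_{r-\alpha+\beta}^{\sigma-\beta}v-(\alpha-\beta)\int_{r-\alpha-\beta}^{\sigma+\beta}v\tag{4}$$
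over $\beta<\alpha<\sigma-c$, where $r=\sigma-\alpha$. The weight is
$$\big[u_\lambda(\alpha)u_\lambda(\sigma-\alpha)\big]\cdot\Big[\omega(\alpha)\frac{u_{a_i}(\sigma-\alpha)}{u_\lambda(\sigma-\alpha)}\Big].$$
The first factor is symmetric and unimodal about $\sigma/2$, and the second is nondecreasing. By the layer-cake formula, it suffices to prove $\int_{\alpha_0}^{\alpha_1}j\ge0$ for intervals $[\alpha_0,\alpha_1]\subset[\beta,\sigma-c]$ with either $\alpha_0+\alpha_1\ge\sigma$ or $\alpha_1=\sigma-c$. Note that $j$ vanishes if $\rho_Z$ is replaced by a constant.

**Case 1: $\alpha_0+\alpha_1\ge\sigma$.** If $\alpha\ge r\ge c$, then $j(\alpha)\ge0$ by (∗). So it is enough to prove $j(\alpha)+j(r)\ge0$ when $\alpha\ge r\ge\max(c,\beta)$.

Put $z=\alpha-r$. By (4), this sum is $\int_0^\infty k(t)\,t\rho_Z(t)\,dt$, where
$$k=(z+2\beta)\mathbf 1_{(|z-\beta|,\,z+\beta)}+4\beta\,\mathbf 1_{(z+\beta,\,\sigma-\beta)}-(\sigma-2\beta)\mathbf 1_{(\sigma-\beta,\,\sigma+\beta)}.$$
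We may replace $\rho_Z(t)$ by $\rho_Z(t)-\rho_Z(\sigma-\beta)$. This difference has the sign of $k$ on the support of $k$, because $\rho_Z\in\mathcal C_c$ and $|z-\beta|+\sigma-\beta\ge2r\ge2c$.

**Case 2: $\alpha_1=\sigma-c$ and $\alpha_0+\alpha_1<\sigma$.** Here $\beta\le\alpha_0<c$. Write $Z=c\xi+Z'$. Then $\rho_{Z'}\in\mathcal C_c$. With $\tilde v(t)=t\rho_{Z'}(|t|)$, formula (3) gives $2c\,v'(t)=\tilde v(t+c)-\tilde v(t-c)$.

Put $s=\alpha-\beta$, $s_0=\alpha_0-\beta$ and $q=\sigma-c-\beta$, so that $r-c=q-s$. Let $\eta_s$ be the odd function with
$$\eta_s(z)=\min\{2\beta z,\ s(s+2\beta-z)_+\}\qquad(z\ge0).$$
Then (4) reads $j=\int\eta_s'(t-r)v(t)\,dt$. Integrating by parts,
$$2c\int_{\alpha_0}^{\alpha_1}j=\int_0^\infty k(t)\,t\rho_{Z'}(t)\,dt,$$
where now
$$k(t)=[\zeta(t)-\zeta(-t)]-[\zeta(t-2c)-\zeta(-t-2c)],\qquad\zeta(t)=\int_{s_0}^q\eta_s(t-q+s)\,ds.$$
We claim there is $t_*\ge2c$ with $k\ge0$ on $[0,t_*]$ and $k\le0$ on $[t_*,\infty)$. Subtracting the constant $\rho_{Z'}(t_*)$ as in Case 1 then finishes the proof.

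We need four properties of $\zeta$.

1. $\zeta\le0$ on $(-\infty,0]$, $\zeta$ is nonnegative and nonincreasing on $[q,\infty)$, and $\zeta(t)=0$ for $|t|\ge q+2\beta$.
2. $\zeta$ is concave and nonincreasing on $(-\infty,-q]$.
3. $\zeta$ is convex on $[-q,q]$.
4. $\zeta(t)\ge\zeta(-t)$ for $0\le t\le q$.

Property 1 follows from the definition. For $t<q$ and $y=(q-t)/2$,
$$\zeta'(t)=\int_{s_0}^q\big(2\beta\,\mathbf 1_{\{s>y\}}-s\,\mathbf 1_{\{y-\beta<s<y\}}\big)\,ds.\tag{5}$$
This is nonpositive and nondecreasing in $y$ for $y\ge q$, and nonincreasing in $y$ for $0\le y\le q$. Properties 2 and 3 follow.

For property 4, the integrand of $\zeta(t)-\zeta(-t)$ is $\eta_s(q-s+t)-\eta_s(q-s-t)$. It is nonnegative if
$$s(2s+2\beta-q-t)_+\ge2\beta(q-s-t),$$
and nonpositive otherwise. This condition persists as $s$ increases, so it suffices to treat $s_0=0$. In that case (5) gives $\zeta'(t)\ge2\beta q-3\beta y$ on $(-q,q)$. Hence $\zeta'(t)+\zeta'(-t)\ge\beta q\ge0$, which proves property 4.

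We now prove the claim. First let $0\le t\le q$. The first bracket in $k$ is nonnegative by property 4. If $t-2c\le-q$, the second bracket is nonpositive by property 2. Otherwise, by property 2, it is at most the increment of $\zeta$ over $[\max(-q,-t-2c),\,t-2c]$. This interval has length at most $2t$, and by convexity the mean slope of $\zeta$ on it is at most the nonnegative mean slope on $[-t,t]$. So $k\ge0$ on $[0,q]$.

For $t\ge q$, write $k(t)=B(t)-\zeta(t-2c)$ with $B(t)=\zeta(t)+\zeta(-t-2c)-\zeta(-t)$. By properties 1 and 2, $B$ is nonnegative, nonincreasing, and zero for $t\ge q+2\beta$. By properties 1 and 3, there is $t_0\in[0,q]$ such that $\zeta\le0$ on $(-\infty,t_0]$ and $\zeta$ is nondecreasing on $[t_0,q]$.

Thus $k\ge0$ up to $\max(q,2c+t_0)$, and $k$ is nonincreasing from there to $q+2c$. Beyond $q+2c$ we have $k\le0$, since $c>\beta$. This proves the claim. $\square$

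## 4. Proof of Theorem 2

**Proposition 7.** Let $a>b\ge0$ be two coordinates of a nonnegative unit vector whose other coordinates are not all zero. Let $W$ be the sum of $a_iY_i$ over those other coordinates. Assume that either

- (i) $\rho_W$ is nonincreasing, or
- (ii) all the other coordinates are at most $b$.

Then replacing $(a^2,b^2)$ by $(a^2-\varepsilon,b^2+\varepsilon)$ strictly increases $A$ for small $\varepsilon>0$.

*Proof.* Let $N(\lambda,\nu)=\mathbb E\rho_W(|\lambda Y+\nu Y'|)$, the density of $\lambda Y+\nu Y'+W$ at the origin. By (2) and Fourier inversion in $\mathbb R^3$,
$$\frac{\partial F}{\partial(b^2)}-\frac{\partial F}{\partial(a^2)}=2\pi^2c_p\,\mathbb E\big[N(Va,b)-N(a,Vb)\big].$$
The bounds following (1) justify the differentiation and the inversion. We must show that the right side is positive. If $b=0$, then (i) holds and this is clear.

Let $b>0$ and fix $V$. Consider $f(\lambda)=N(\lambda,\nu)$ with $\nu=Vab/\lambda$, for $\lambda\ge\lambda_0=\max(Va,b)$. Here $\nu\le\lambda$ and $\lambda_0<a$. By symmetry of $N$, it suffices to show that $f$ is strictly decreasing.

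By (3),
$$(\beta\partial_\beta-\alpha\partial_\alpha)\,\mathcal M_\beta\rho_W(\alpha)=\frac{J(\alpha,\beta)}{2\alpha\beta}.$$
Since $J$ is antisymmetric, $-f'(\lambda)$ is a positive multiple of
$$\iint_{\alpha>\beta>0}J(\alpha,\beta)\,u_\lambda(\alpha)u_\nu(\beta)\Big(1-e^{-(\nu^{-p}-\lambda^{-p})(\alpha^p-\beta^p)}\Big)\,d\alpha\,d\beta.$$
This is nonnegative: pointwise in case (i), and by Proposition 6 in case (ii).

Up to an elementary factor, $N$ is a Laplace transform in $(\lambda^{-p},\nu^{-p})$, so $f$ is real analytic. It is positive, and it tends to $0$ because it is bounded by $\sup\rho_{\lambda Y}$. Hence $f$ is strictly decreasing. $\square$

*Proof of Theorem 2.* Let $a_1\ge\dots\ge a_n\ge0$ be a local maximizer. If $a_3=0$, then $A(a)=1/\|a\|_p$, which forces $a_1=a_2$. If $a_3>0$, then $a_1=a_2$ by Proposition 7(ii). If $a_3>a_n$, Proposition 5(a) lets us apply Proposition 7(i) to the pair $(a_3,a_n)$, a contradiction. $\square$

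## 5. The shape of $\varphi$

Put $\Phi(y)=\varphi(\sqrt{y/c_p})$, an entire function. Let $\Phi_k=(-1)^k\Phi^{(k)}$ and $U=V^2$. By (2),
$$\Phi_{k+1}(y)=\mathbb E\big[U^k\Phi_k(Uy)\big],\qquad\Phi(0)=1.\tag{6}$$
Let $y_k\in(0,\infty]$ be the first positive zero of $\Phi_k$. We have $y_0<\infty$, since $e^{-|s|^p}$ is not positive definite for $p>2$. By (6), $y_{k+1}\ge y_k$, with strict inequality if $y_k$ is finite.

On $[0,y_k)$ let $\ell_k=\Phi_{k+1}/\Phi_k$. Write $\ell=\ell_0$ and $\ell[w,z]=(\ell(z)-\ell(w))/(z-w)$.

**Lemma 8.**

- (a) Each $\ell_k$ is strictly increasing and convex. In particular, $\Phi(y)\le e^{-y-\theta y^2/2}$ on $[0,y_0]$, where $\theta=1-\mathbb EU$.
- (b) For $0\le w<y_0$, the function $z\mapsto\ell[w,z]\Phi(z)$ is nonincreasing on $(w,y_0)$.
- (c) $y_0>1.5$, $y_1\ge e$ and $y_2\ge4$.
- (d) For $y>0$ we have $\Phi(y)>-0.22$ and $|\Phi(y)|\le(\pi y)^{-1/2}$. For $y\ge y_0$ we have $|\Phi(y)|\le\delta:=1/(2\sqrt\pi)$.

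*Proof.* (a) By (6), $\ell_k(y)=\mathbb E\big[U^k\exp\int_{Uy}^y\ell_k\big]$. By induction on the degree, all Taylor coefficients of $\ell_k$ at $0$ are positive. By Pringsheim's theorem, the series converges on $[0,y_k)$. Finally, $\ell(0)=1$ and $\ell'(0)=\theta$.

(b) The function equals $g(z)/(z-w)$, where $g=\Phi_1-\ell(w)\Phi$. We need $h(z):=(z-w)g'(z)-g(z)\le0$. We have $h(w)=0$ and
$$h'(z)=(z-w)\Phi_2(z)\big(\ell_2(z)-\ell(w)\big).$$
This can change sign only from negative to positive, so it suffices to check $h(y_0)\le0$.

With $d=y_0-w$ and $b=\ell_1(y_0)$, that inequality reads $d\,\ell(w)\le1+bd$. It holds because $\ell_1\le b$ on $[w,y_0]$, so
$$\frac1{\ell(w)}=\int_w^{y_0}\frac{\Phi_1(s)}{\Phi_1(w)}\,ds\ge\frac{1-e^{-bd}}b\ge\frac d{1+bd}.$$

(c) The density of $V$ divided by $v^2$ is increasing, so $\mathbb EU\ge3/5$. On $[0,y_0]$, convexity gives $\Phi(Uy)\le1-U+U\Phi(y)$. Hence $-\Phi'\le\frac25+\frac35\Phi$ there, and $y_0\ge\frac53\log\frac52>1.5$.

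Let $k\in\{1,2\}$ with $y_k<\infty$, and let $z$ maximize $y^k\Phi_k(y)$ on $[0,y_k]$. By (6), $y^k\Phi_{k+1}(y)\le z^k\Phi_k(z)$ on that interval. Since $\Phi_k(z)=\int_z^{y_k}\Phi_{k+1}$, we get
$$1\le z^k\int_z^{y_k}y^{-k}\,dy.$$
The right side is at most $y_1/e$ for $k=1$, and at most $y_2/4$ for $k=2$.

(d) The first bound follows from $\operatorname{sinc}>-0.22$. Next,
$$y\,\Phi(y)^2\le\frac{\Gamma(1+3/p)}{6\,\Gamma(1+1/p)^3}\le\frac1\pi,$$
because the middle expression increases with $1/p$ and equals $1/\pi$ at $p=2$. This gives $|\Phi|\le\delta$ on $[4,\infty)$. For $y_0\le y\le4$, convexity of $\Phi$ on $[0,4]$ gives $\Phi(y)\le\max(0,\Phi(4))\le\delta$, while $\Phi(y)>-0.22>-\delta$. $\square$

For $0<h\le1.2$, let $\mathbb E_h$ denote the average over $[2.7-h,\,2.7+h]$ with respect to $y^{-1/2}dy$.

**Lemma 9.** For every continuous nonincreasing $\chi\ge0$,
$$\int_{y_0}^\infty\chi\,\Phi^2\,\frac{dy}{\sqrt y}\le\Big(\sup_h\mathbb E_h\chi\Big)\int_{y_0}^\infty\Phi^2\,\frac{dy}{\sqrt y}.\tag{7}$$
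Moreover, for $s>0$,
$$\mathbb E_he^{-sy}\le\min\Big\{e^{-2.6s+0.32s^2},\ \frac{0.56\,e^{-1.5s}}s\Big\}.\tag{8}$$

*Proof.* By Lemma 8(c), $g=\Phi^2\mathbf 1_{(y_0,\infty)}$ vanishes on $[0,1.5]$ and is nondecreasing on $[0,2.7]$. Since $\Phi_1$ is convex on $[0,4]$,
$$\Phi(2.7-h)-\Phi(2.7+h)\ge2h\,\Phi_1(2.7)>0.$$
Hence $g(2.7+h)\ge g(2.7-h)$. So $g$ is a mixture of indicators of the intervals $[2.7-h,2.7+h]$, plus a nonnegative function supported on $[2.7,\infty)$. On that half-line $\chi\le\chi(2.7)=\lim_{h\to0}\mathbb E_h\chi$. This proves (7).

We have $\mathbb E_hy=\frac13\big(5.4+\sqrt{2.7^2-h^2}\big)>2.6$. A variable $X$ with nonincreasing density on $[0,L]$ satisfies $\mathbb EX^2\le\frac23L\,\mathbb EX$, so its variance is at most $L^2/9$. Applied to the densities proportional to $e^{-sy}y^{-1/2}$, this shows that the second derivative of $s\mapsto\log\mathbb E_he^{-sy}$ is at most $2.4^2/9=0.64$. The first bound in (8) follows.

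The density of $\mathbb E_h$ is at most $\sqrt{2.7/1.5}/(2h)$. Therefore
$$\mathbb E_he^{-sy}\le\sqrt{1.8}\;e^{-2.7s}\,\frac{\sinh(1.2s)}{1.2s},$$
which gives the second bound. $\square$

## 6. Proof of Theorem 1

Let $m=n-2\ge4$. By Theorem 2, a maximizer is proportional to $(1,1,\sqrt x,\dots,\sqrt x)$ with $0\le x\le1$. The range $1/2\le x<1$ is excluded by Propositions 5(b) and 7(i), applied to the first and last coordinates.

By (1), the value of $A$ on this family is a constant multiple of
$$\mu(x)=\sqrt{2+mx}\int_0^\infty\Phi(y)^2\,\Phi(xy)^m\,\frac{dy}{\sqrt y}=\mu_0(x)+\mu_1(x),$$
where $\mu_0$ is the contribution of $[0,y_0]$ and $\mu_1$ that of $[y_0,\infty)$. It remains to prove
$$\mu(x)<\max\{\mu(0),\mu(1)\}\qquad(0<x\le1/2).\tag{9}$$

**Step 1: the part before the first zero.** Let $P(y)=\Phi(y)^2\Phi(xy)^m$. Integration by parts gives
$$\frac12\int_0^{y_0}P\,\frac{dy}{\sqrt y}=\int_0^{y_0}\big(2\ell(y)+mx\,\ell(xy)\big)P\sqrt y\,dy.$$
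Using this after differentiating $\mu_0$, we obtain, for $0\le x<1$,
$$\mu_0'(x)=\frac{2m(1-x)}{\sqrt{2+mx}}\,I(x),\qquad I(x)=\int_0^{y_0}y^{3/2}\,\ell[xy,y]\,P(y)\,dy>0.$$
Substitute $y=z/(1+mx)$:
$$(1+mx)^{5/2}I(x)=\int_0^{(1+mx)y_0}z^{3/2}\,\big\{\ell[xy,y]\Phi(y)\big\}\,\big\{\Phi(y)\Phi(xy)^m\big\}\,dz.$$

Fix $z$ and increase $x$. Then $y$ decreases and $xy\le y$ increases, while $y+m\cdot xy=z$ stays fixed. The first factor in braces is nondecreasing, by Lemma 8(b) and convexity of $\ell$. The second is nondecreasing, by log-concavity of $\Phi$. So $(1+mx)^{5/2}I(x)$ is nondecreasing.

For $s\ge0$, the function $(1+\frac{11}{12}s)^3(1+s)^{-5/2}(2+s)^{-1/2}$ is also nondecreasing. Indeed, its logarithmic derivative is $2.5s/\big((12+11s)(1+s)(2+s)\big)$. Put
$$\kappa_0(x)=\Big(\frac{1-x}{1+\frac{11}{12}mx}\Big)^2.$$
Then $-\kappa_0'(x)$ is a constant multiple of $(1-x)(1+\frac{11}{12}mx)^{-3}$, so $\mu_0'/(-\kappa_0')$ is nondecreasing. Comparing integrals over $[x,1]$ and $[0,1]$ gives
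$$\kappa(x):=\frac{\mu_0(1)-\mu_0(x)}{\mu_0(1)-\mu_0(0)}\ge\kappa_0(x).$$

By definition, $\mu_0(x)=\kappa\mu_0(0)+(1-\kappa)\mu_0(1)$, with $0\le\kappa\le1$. So (9) follows once we show
$$\mu_1(x)<\kappa\,\mu_1(0)+(1-\kappa)\,\mu_1(1).\tag{10}$$

**Step 2: the part after the first zero.** Put
$$s=mx,\qquad K=\frac{\sqrt{1+s/2}}{\kappa_0},\qquad \chi(y)=\max(e^{-sy},\delta^m).$$
By Lemma 8(a) and (d), $|\Phi(xy)|^m\le\chi(y)$. So (7) gives
$$\mu_1(x)\le\sqrt{1+s/2}\;\mu_1(0)\,\sup_h\mathbb E_h\chi.$$
Also $\mu_1(1)\ge-\varepsilon_m\mu_1(0)$, where $\varepsilon_m=0$ for even $m$, and $\varepsilon_m=\sqrt{1+m/2}\,(0.22)^m<0.001$ for odd $m\ge5$. Since $\mu_1(0)>0$ and $\kappa\ge\kappa_0$, inequality (10) follows from
$$K\sup_h\mathbb E_h\chi+\varepsilon_m(\kappa_0^{-1}-1)<1.\tag{11}$$
This inequality no longer involves $p$.

**Step 3: proof of (11) for $0<s\le1.2$.** Here $x\le s/4\le0.3$. Since $e^{-0.3\cdot3.9}>\delta$, we have $\chi(y)=e^{-sy}$ for $y\le3.9$.

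Use $\log(1+z)\le z-z^2/4$ on $[0,1.1]$ and $-\log(1-z)\le z+\frac23z^2$ on $[0,0.3]$. They give
$$\log K\le\tfrac12\log(1+\tfrac s2)+2\log(1+\tfrac{11s}{12})-2\log(1-\tfrac s4)\le\tfrac{31}{12}s-0.36s^2.$$
By (8), the first term of (11) is at most $e^{-s/60}\le1-0.016s$.

Next, $\kappa_0^{-1}\le(1+\frac{11}{12}s)^2/(1-\frac s4)^2$. This bound is convex in $s$, and equals $1$ at $s=0$ and $9$ at $s=1.2$. So the second term of (11) is at most $0.007s$, and (11) holds.

**Step 4: proof of (11) for $1.2\le s\le m/2$.** Put $Q(s)=0.56\,Ke^{-1.5s}/s$. By (8), the left side of (11) is at most
$$Q+K\delta^m+\varepsilon_m/\kappa_0.$$

Let $m=4$, so that $\varepsilon_m=0$ and $s\le2$. Differentiating in $s$,
$$(\log K)''=-\frac1{2(2+s)^2}-\frac2{(s+12/11)^2}+\frac2{(4-s)^2}>-0.18,\qquad(\log K)'>1.$$
So $K$ is convex. So is $Q$, since $(\log Q)''=(\log K)''+s^{-2}>0$. It therefore suffices to check the endpoints, where $\delta^4=1/(16\pi^2)$:

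| $s$ | $K$ | $Q$ | $K\delta^4$ |
|---|---|---|---|
| $1.2$ | $<11.39$ | $<0.88$ | $<0.08$ |
| $2$ | $<45.42$ | $<0.64$ | $<0.29$ |

In both rows $Q+K\delta^4<1$.

Let $m\ge5$. Then
$$(\log Q)'=-1.5+\frac1{2(2+s)}+\Big(\frac2{s+12/11}-\frac1s\Big)+\frac2{m-s}\le-1.5+0.16+0.44+0.8<0.$$
So $Q\le Q(1.2)\le0.88\,(0.7/0.76)^2<0.75$. Since $x\le1/2$,
$$K\delta^m+\frac{\varepsilon_m}{\kappa_0}\le\Big(2+\frac{11m}{12}\Big)^2\Big(\sqrt{1+\tfrac m4}\;\delta^m+\sqrt{1+\tfrac m2}\;(0.22)^m\Big).$$
The right side decreases for $m\ge5$, and it is less than $0.16$ at $m=5$.

This proves (11), and with it Theorem 1. $\square$

## 7. Proof of Corollary 3

(a) By Theorem 1, it suffices to show $\mu'(0)>0$. This is equivalent to $4c_p\int t^2\varphi^2\big/\int\varphi^2<1$. By Plancherel's theorem, with $b=1/p$, the left side equals
$$2^{2b-1}\,\frac{\Gamma(2-b)\,\Gamma(3b)}{\Gamma(1+b)^2}.$$
This is log-convex on $[\frac14,\frac12]$, because $(\log\Gamma)''$ is positive and decreasing and $3b\le1+b$. It equals $0.969\ldots$ at $b=\frac14$ and $1$ at $b=\frac12$. So it is less than $1$ on $[\frac14,\frac12)$.

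(b) and (c). Suppose $n\ge6$ and $D_n\ge T_p$. By Theorem 1, $a^{(n)}$ is not a maximizer in dimension $n+1$, so $D_{n+1}>D_n$. The sequence therefore increases strictly from that point on, and its limit satisfies $G_p>T_p$. This gives (b). For $p\ge p_0$ it shows that $D_n<T_p$ for all $n\ge6$. This gives (c), with lower dimensions covered by appending zeros.

(d) It suffices to show $D_6<T_p$. The number $\theta=1-\Phi''(0)$ equals
$$1-\frac{3\,\Gamma(1+1/p)\,\Gamma(1+5/p)}{5\,\Gamma(1+3/p)^2}.$$
It increases with $p$ [BE, Section 3], and $T_p/G_p$ increases for $p\ge5$ [K, Lemma 3.1(b)]. Evaluating at $p=13$ gives $\theta>0.38$ and $T_p/G_p>0.982$ for all $p\ge13$.

By (1), $D_6/G_p=\sqrt{6/\pi}\int_0^\infty\Phi^6y^{-1/2}dy$. By Lemma 8(a) and $e^{-z}\le1-z+z^2/2$, the interval $[0,y_0]$ contributes at most
$$1-\frac{0.38}{16}+\frac{35\,(0.38)^2}{1536}<0.9796.$$
By Lemma 8(c) and (d), the rest contributes at most $\sqrt{6/\pi}\;\delta^6\,(4-2\sqrt{1.5}+0.8)<0.0017$. The sum is less than $0.982$. $\square$
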